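# On the global regularity and uniqueness of the kinetics of a condensed Bose gas

Claude

*Autonomous unpublished manuscript*

**Abstract.** Below the transition temperature, a spatially homogeneous Bose gas is described by a quantum Boltzmann equation for the thermal cloud, with collision operator $C_{12}+C_{22}$, coupled to the density of the condensate. We study the radial problem for the quadratic dispersion law, with no cut-off and with conservation of the total mass. Without a condensate, solutions can blow up. We prove that a condensate of any positive mass makes the problem globally well posed, for arbitrarily large data that have the $1/x$ singularity of the equilibria at zero energy. The cloud behaves like $\Theta(t)/x$ at all times, and the condensate obeys the growth law predicted by Spohn. The solution is unique among all conservative measure solutions of the Boltzmann–Nordheim equation. The proof rests on a one-sided modulus of continuity for $\log f$ and on a minimum principle for measure solutions.

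**Keywords:** quantum kinetic theory; Bose–Einstein condensate; Boltzmann–Nordheim equation; uniqueness; nonlocal maximum principle.

## 1 Introduction

The kinetic theory of bosons began with Nordheim [19]. Kirkpatrick and Dorfman [13] and Zaremba, Nikuni and Griffin [24] extended it below the transition temperature. There two collision processes compete: $C_{22}$ acts between excited atoms, and $C_{12}$ exchanges atoms between the thermal cloud and the condensate. The basic mathematical question is whether the coupled system determines the evolution for all times.

Soffer and Tran [21] obtained global existence and uniqueness in weighted $L^1$ spaces for a radial, homogeneous model with the Bogoliubov dispersion law. They froze the condensate density and cut off $C_{22}$ at small momenta. As they point out, the number of atoms is then not conserved, and bounds beyond $L^1$ remain open. We remove both simplifications and prove pointwise bounds. We do this for the quadratic dispersion law, which is the regime in which $C_{22}$ is known to produce blow-up.

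**The model**

Let $x=|p|^2/2$. The occupation number $f(t,x)$ of the cloud and the condensate density $n(t)$ satisfy (cf. [20, 22])

$$\partial_tf=C_{12}[f]+C_{22}[f],\qquad n(t)+\int_0^\infty\sqrt x\,f\,dx=N,\tag{1.1}$$

where, with $x_1=x$, $x_2=x_3+x_4-x\ge0$ and $f_i=f(x_i)$,

$$C_{12}[f]=\frac n{\sqrt x}\Big(Q[f]+2\int_x^\infty f-xf\Big),$$

$$Q[f](x)=2\int_0^\infty f(b)\big[f(x+b)+1_{b<x/2}f(x-b)-2\cdot1_{b<x}f(x)\big]db,$$

$$C_{22}[f]=\iint\frac{\min_i\sqrt{x_i}}{\sqrt x}\big[f_3f_4(1+f_1+f_2)-f_1f_2(1+f_3+f_4)\big]dx_3dx_4 .$$

This is the hard sphere Boltzmann–Nordheim equation for the measure $F=n\delta_0+\sqrt x\,f$. For a general measure $F$, this decomposition defines $n=F(\{0\})$ and a measure $f$ on $(0,\infty)$.

**Definition 1.1** (Lu [15]; see [3]). A *measure solution* is a family of nonnegative measures $F_t$ on $[0,\infty)$, with constant finite mass $N$ and energy $\int x\,dF_t$, such that for all $\varphi\in C_b^2$

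$$\frac d{dt}\int\varphi\,dF=\iiint\mathcal K[\varphi]\,dF\,dF\,dF+\iint\mathcal J[\varphi]\,dF\,dF.\tag{1.2}$$

Here $\mathcal J[\varphi](y,z)=\frac12\int_0^{y+z}\mathcal K[\varphi]\sqrt x\,dx$, and, with $x_*=(y+z-x)_+$,

$$\mathcal K[\varphi](x,y,z)=\sqrt{\frac{\min(x,x_*,y,z)}{xyz}}\,\big[\varphi(x)+\varphi(x_*)-\varphi(y)-\varphi(z)\big],$$

extended by continuity.

Lu [15] proved that every datum of finite mass and energy has a global measure solution. Escobedo and Velázquez [10] showed that bounded solutions can blow up and condense in finite time. Further results on the onset and growth of the condensate are in [16, 18, 23]. Local well-posedness holds when $\int x^{-1/2}dF<\infty$ [17], a condition that excludes a condensate. The global perturbative theory of [9], for the cubic part of the equation, concerns nonsingular equilibria.

Much less is known about regularity when $n>0$. Following the simulations of Semikoz and Tkachev [20], Spohn [22] assumed that $xf(t,x)$ has a finite limit at $x=0$ and derived the law (1.3) below. He left open whether Lu's solutions solve the resulting system.

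For the system *without* $C_{22}$, Cortés and Escobedo [4] constructed weak solutions. Escobedo analysed its linearization [6] and constructed local classical solutions [7, 8]; their positivity and global existence are listed as open in [7]. The global results of [1, 2] also omit $C_{22}$, and their kernels vanish at small momenta.

**Definition 1.2.** A measure solution is *regular* on $[0,T]$ if $n>0$, $\int x^2dF_t$ is bounded, and $f$ is a function such that:

- (R1) $f(t,x)\le C/x$;
- (R2) $f(t,y)\le\big(1+C(y-x)^{1/4}\big)f(t,x)$ for $x<y$;
- (R3) $xf(t,x)\to\Theta(t)$ as $x\to0$, uniformly in $t$, where $\Theta$ is continuous and positive.

These statements are understood for every $t$ and almost every $x,y$.

**Theorem 1.1.** *Let $n_0>0$ and $f_0=e^{\psi_0}g_0$, where $g_0\ge0$ is nonincreasing and $\psi_0$ is bounded and uniformly Hölder continuous of order $1/4$. Assume that*

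$$\int_0^\infty x^{5/2}f_0\,dx<\infty,\qquad\lim_{x\to0}xf_0(x)\in(0,\infty).$$

*Then there is exactly one measure solution on $[0,\infty)$ with $F_0=n_0\delta_0+\sqrt xf_0$. It is regular on every interval $[0,T]$, it satisfies (1.1) almost everywhere, and*

$$n'(t)=n(t)\Big(\frac{\pi^2}6\Theta(t)^2-\int_0^\infty xf(t,x)\,dx\Big).\tag{1.3}$$

Uniqueness in so large a class requires some information about arbitrary measure solutions near $x=0$. The following minimum principle provides it.

**Theorem 1.2.** *Let $F_t$ be any measure solution on $[0,T]$ with $n(0)>0$. Suppose that $f_0\ge\alpha_0x^{-1}(1-x/R)_+^3$ for some $\alpha_0>0$ and $0<R\le1$. Then there is $\Lambda$ such that*

$$f_t\ge e^{-\Lambda t}\alpha_0x^{-1}(1-x/R)_+^3\qquad(0\le t\le T).$$

**Remark 1.1.** No smallness is assumed. The factorization of $f_0$ holds for every positive, locally Lipschitz function that is nonincreasing near $0$ and near $\infty$. It also holds for the truncated Bose–Einstein distributions of evaporative cooling. The cloud may be arbitrarily concentrated and the condensate arbitrarily small.

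**Remark 1.2.** For every datum of positive mass and energy, Cai and Lu [3] construct a measure solution that converges in total variation, at an algebraic rate, to the Bose–Einstein equilibrium. For our data, uniqueness identifies it with the solution of Theorem 1.1.

**Remark 1.3.** We do not treat the instant of nucleation ($n_0=0$), the Bogoliubov dispersion law, or non-radial and inhomogeneous data.

Three methods are borrowed: preserved moduli of continuity from Kiselev, Nazarov and Volberg [14], doubling of variables from Ishii and Lions [11], and commutator estimates from DiPerna and Lions [5]. The ordered weak formulation and its positivity on convex functions come from [10, 16], and the weak form of $Q$ was studied in [12]. The main new observation is that $Q$ opposes any increase of $f$ in $x$, with a margin that absorbs $C_{22}$ at every amplitude.

The paper is organized as follows.

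- Section 2 proves Theorem 1.1.
  - Section 2.1 shows that the condensate mass of a measure solution cannot jump. The cloud therefore has little mass at low energies.
  - Section 2.2 uses this to propagate (R2) for an approximate equation.
  - Section 2.3 derives (R1) and (R3) by barrier arguments, which (R2) makes possible.
  - Section 2.4 proves weak–strong uniqueness, and Section 2.5 concludes.
- Section 3 proves Theorem 1.2, using only Section 2.1.

## 2 The quantum Boltzmann equation

Throughout, $C$ and $c_0$ are positive constants that may change from line to line. We write

$$\Delta_z\varphi(x)=\varphi(x+z)+\varphi(x-z)-2\varphi(x),\qquad m(r)=F((0,r]).$$

### 2.1 Mass and moments of measure solutions

#### 2.1.1 The weak formulation

Order the three energies in (1.2) as $a<b<c$. If $F$ has atoms, break ties by independent uniform labels. Then

$$\frac d{dt}\int\varphi\,dF=\int\mathcal A\varphi\,df+\mathcal S[\varphi]+\iint\mathcal J[\varphi]\,dF\,dF,\tag{2.1}$$

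where

$$\mathcal A\varphi(c)=2\iint_{0\le a<b<c}\Delta_{b-a}\varphi(c)\,F(da)f(db),$$

$$\mathcal S[\varphi]=2\iiint_{0<a<b<c<a+b}\sqrt{a+b-c}\,\big[\varphi(c)+\varphi(a+b-c)-\varphi(a)-\varphi(b)\big]f(da)f(db)f(dc).$$

The operator $\mathcal A$ generates symmetric jumps of the most energetic particle, and its part $a=0$ gives $nQ[f]$. The bracket in $\mathcal S$ equals

$$\int_0^{c-a}\!\!\int_0^{c-b}\varphi''(a+b-c+s+s')\,ds'ds,\qquad\text{where } c-a,\ c-b\le b.\tag{2.2}$$

Thus the first two terms on the right of (2.1) are nonnegative when $\varphi$ is convex. Finally, $\mathcal J[\varphi](y,z)$ integrates the bracket of $\mathcal K$ against a nonnegative measure of mass at most $\sqrt{\max(y,z)}$.

**Lemma 2.1.** *If $\int x^2dF_0<\infty$, then $\int x^2dF_t$ is bounded on $[0,T]$.*

**Proof.** Take $\varphi(0)=\varphi'(0)=0$ and $\varphi''=2(1-x/k)_+$. This test function is admissible because energy is conserved. The cubic terms are at most $CN^2\int x\,dF$.

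Since $\varphi'$ is concave, for $z\le y$ the bracket in $\mathcal J$ is at most $z\varphi'(y)\le2z\varphi(y)/y$. Hence $\mathcal J[\varphi]\le2z(1+\varphi(y))$. Apply Gronwall's lemma and let $k\to\infty$. ∎

#### 2.1.2 Continuity of the condensate mass

The first step of the next proof is a known argument (cf. [4, 12, 16]).

**Proposition 2.1.** *Let $F_t$ be a measure solution on $[0,T]$ with $n(0)>0$. Then $n$ is positive and continuous, $m(r)\to0$ uniformly in $t$ as $r\to0$, and*

$$\int_0^Tm(r)^2dt\le Cr\qquad(r>0).\tag{2.3}$$

**Proof. Step 1: Positivity and (2.3).** For $r\le1$, let $N_r=\int(1-x/r)_+^3dF$. Among the cubic terms keep only $a=0$ and $b,c\in(r/4,r/2]$. This gives

$$N_r'\ge-CN_r+c_0\,n\,r^{-1}F((r/4,r/2])^2 .$$

Since $N_r\downarrow n$ as $r\to0$, the function $e^{Ct}n$ is nondecreasing and upper semicontinuous. So $n$ is bounded below and right-continuous. Integrating in time and summing over dyadic scales gives (2.3).

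**Step 2: There are no jumps.** Suppose that $n(t_*)-n(t_*-)=J>0$. Put $\phi_r=r/(x+r)$. For $z\le c$ we have $\Delta_z\phi_r(c)\le2z^2/(c+r)^2$. By (2.2), the bracket in $\mathcal S[\phi_r]$ is at most $\Delta_b\phi_r(b)$. Therefore

$$-C\le\frac d{dt}\int\phi_r\,dF\le C+C\int\frac x{(x+r)^2}dF.$$

Let $r\le1/4$ and $V=\int(\phi_{\sqrt r}-\phi_r)dF$. The last integral above is at most $2V/r$, so $V'\ge-C-CV/r$. Also $V(t_*)\to0$ as $r\to0$.

Fix $L$ and let $r\to0$. Uniformly for $t\in[t_*-Lr,t_*)$, we obtain

$$V(t)\le e^{CL}(V(t_*)+r)=o(1),\qquad\int\phi_{\sqrt r}\,dF_t\ge n(t_*)-CL\sqrt r .$$

Hence $\int_{x>0}\phi_r\,dF_t\ge J/2$ on a time interval of length $Lr$.

On the other hand, this integral is at most $\sum_{j\ge0}2^{1-j}m(2^jr)$. By (2.3), its norm in $L^2(0,T)$ is at most $C\sqrt r$. Thus $LJ^2\le C$ for every $L$, a contradiction.

So $n$ is continuous. By Dini's theorem $N_r\to n$ uniformly, and hence $m(r)\to0$ uniformly. ∎

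#### 2.1.3 A Kato inequality

The total jump rate of $\mathcal A$ can be infinite. For $\zeta>0$ we isolate the small jumps:

$$\mathcal Dh=2\iint_{0\le a<b\le\zeta}\Delta_{b-a}h\;F(da)f(db).$$

**Lemma 2.2.** *Let $h_t,S_t$ be signed measures on $(0,\infty)$, locally bounded uniformly in $t$, with $h_t$ weakly continuous. Assume that $\partial_t(\sqrt xh)=\mathcal Dh+S$ for $x>2\zeta$. Then there is a Borel function $0\le\sigma(t,x)\le1$ with $\sigma h=h_+$ such that*

$$\partial_t(\sqrt xh_+)\le\mathcal Dh_++\sigma S\qquad(x>2\zeta),$$

*weakly in $x$ and in integrated form in $t$.*

**Proof.** Let $H=\sqrt xh$, and let the index $\epsilon$ denote convolution in $x$ with an even mollifier. The commutator $r_\epsilon=h_\epsilon-x^{-1/2}H_\epsilon$ satisfies, locally, $\|r_\epsilon\|_{L^1}\le C\epsilon$ and $\|r_\epsilon'\|_{L^1}\le C$. Hence $\|\Delta_zr_\epsilon\|_{L^1}\le C\sqrt{\epsilon z}$ and $\|\mathcal Dr_\epsilon\|_{L^1}\le CN^2\sqrt\epsilon$.

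Multiply

$$\partial_tH_\epsilon=\mathcal D(x^{-1/2}H_\epsilon)+\mathcal Dr_\epsilon+S_\epsilon$$

by $1_{H_\epsilon>0}$, and use $1_{g>0}\Delta_zg\le\Delta_zg_+$. Let $\sigma$ be a weak-$*$ limit of $(1_{H_\epsilon>0})_\epsilon$ in $L^\infty((|h|+|S|)dt)$. Since $1_{H_\epsilon>0}H_\epsilon\rightharpoonup H_+$, both assertions follow. ∎

### 2.2 One-sided Hölder estimates

#### 2.2.1 The approximate equation

Let $\eta>0$ be small and $\varrho(x)=\sqrt{x+\eta}$. In Sections 2.2 and 2.3, every square root in $C_{12}$ and $C_{22}$ is replaced by $\varrho$, and $F=n\delta_0+\varrho f$. On $[0,1/\eta]$, with $f$ extended by zero, we solve

$$\partial_tf=C_{12}[f]+C_{22}[f]-\Lambda_\eta f\,(f-1/\eta)_+^3,\qquad n=N-\int\varrho f,\tag{2.4}$$

$$f(0,x)=\eta^4+\frac1\eta\int_x^{x+\eta}\min(f_0,1/\eta).$$

These data satisfy $\varrho f(0)\to\sqrt xf_0$ in $L^1((1+x^2)dx)$.

Equation (2.4) is an ordinary differential equation in $\mathrm{Lip}[0,1/\eta]$. We fix $\Lambda_\eta$ so large that $f$ cannot reach $2/\eta$ while $n\ge0$. Then $f$ remains positive, and its Lipschitz norm grows at most exponentially. So the solution exists as long as $n\ge0$.

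For $\varphi(0)=0$, identity (2.1) holds with $\varrho$, except for the sink and the outflow beyond $1/\eta$. Both only remove particles. The energy is therefore nonincreasing, and the second moment is bounded uniformly in $\eta$, as in Lemma 2.1. The collision terms increase $\int\varrho f$ at rate at most $n\int xf$, so the total mass removed by the sink is also bounded.

Until the end of Section 2.3 we work on an interval $[0,t_\eta]\subset[0,T]$ on which

$$n\ge n_*>0,\qquad m(r_0)\le\epsilon_1n_*.\tag{2.5}$$

Here $\epsilon_1\le1/60$ is an absolute constant, fixed in Proposition 2.5. Constants may depend on $F_0,T,n_*,r_0$, but not on $\eta$.

Split $C_{22}=C_{22}^1+C_{22}^2$ into its quadratic and cubic parts. For $0\le a,c\le x$ and $X\ge2c$, put

$$P^c(X)=\int_c^{X-c}f(b)f(X-b)\,db,$$

$$Q^a[f](x)=Q[f(a+\cdot)](x-a)=P^a(x+a)+2\int_a^\infty f(b)f(x+b-a)\,db-4f(x)\int_a^xf.$$

Let $R^c(x)$ be the integral of $f_3f_4(f_1+f_2)-f_1f_2(f_3+f_4)$ over $\{x_2,x_3,x_4>c\}$, with no kernel. In each of the three terms containing $f_1$, take the arguments of the other two factors as variables. This gives $R^c=G^c-f\nu^c$, where

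$$G^c(x)=\int_c^\infty f(b)P^c(x+b)\,db,\qquad\nu^c(x)=2\iint_{c<a<b}f(a)f(b)\big[1_{a+b<x+c}+1_{b-a<x-c}\big]da\,db .$$

Note that $\nu^x(x)=0$. Setting each of $x_2,x_3,x_4$ in turn equal to $a$, we find

$$B^a(x):=-\partial_aR^a(x)=f(a)Q^a[f](x)+f(x)P^a(x+a)-2f(x)\int_a^\infty f(b)f(x+b-a)\,db.\tag{2.6}$$

With $c_s(x)=(s^2\varrho(x)^2-\eta)_+$, the layer cake formula for the kernel reads

$$C_{22}^2[f](x)=\int_0^1R^{c_s(x)}(x)\,ds=G^x(x)+\frac1{\varrho(x)}\int_0^x\varrho(a)B^a(x)\,da.\tag{2.7}$$

#### 2.2.2 Contact pairs

We use the concave modulus

$$\omega(d)=\epsilon_0\log(1+Ad^{1/4}),\qquad A\ge1,$$

where $\epsilon_0\le1$ is an absolute constant, fixed in Proposition 2.2. For $\lambda\ge1$,

$$\omega(\lambda d)\le\lambda^{1/4}\omega(d),\qquad\omega(\lambda d)\le\omega(d)+\tfrac{\epsilon_0}4\log\lambda.\tag{2.8}$$

Suppose that

$$f(y')\le e^{\omega(y'-x')}f(x')\quad\text{for all }0\le x'<y',\tag{2.9}$$

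with equality at a *contact pair* $0\le x<y\le1/\eta$. Set

$$d=y-x,\qquad K=e^{\omega(d)},\qquad\xi=\frac1{\varrho(x)}-\frac1{\varrho(y)},\qquad u(z)=e^{\omega(d)-\omega(d+z)}.$$

Then $f(x-z)\ge u(z)f(x)$ for $-d\le z\le x$, and $f(x)\le f\le Kf(x)$ on $[x,y]$. Define

$$D(b)=\sup_{0\le z\le b}\Big(2-u(z)-\frac{f(x+z)}{f(x)}\Big)_+,\qquad\mathcal E=xf(x)+\int_x^yf+\int_0^xfD.$$

We have $D\le2$. Since $u$ is convex and $u(0)=1$, also $D=0$ on $[0,d]$.

The estimates of Sections 2.2.2–2.2.4 are homogeneous in $f$, so we normalize $f(x)=1$. With $b'=x+a-b$, we have $(f(b)-u(b'-a))(f(b')-u(b-a))\ge0$. This gives

$$Q^a[f](x)\ge-x-2\int_a^xf(b)\big[2-u(b-a)-f(x+b-a)\big]db+2\int_x^\infty f(b)f(x+b-a)\,db.\tag{2.10}$$

**Lemma 2.3.** *Let $0\le c\le x$, $c\le c'\le c+d$ and $X\ge x+c$. Then*

$$K^{-1}P^{c'}(X+d)\le P^c(X)+\int_{c'-d}^c\lambda(a)f(X-a)\,da,$$

*where $\lambda(a)=\min(1,f(a))$ for $a\ge0$, and $\lambda(a)=1$ for $a<0$.*

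**Proof.** For $z\in[c,c+d)$, define $z'\in[c,c+d)$ and the integer $J\ge-1$ by $z+z'+Jd=X$. The map $z\mapsto z'$ preserves Lebesgue measure. By (2.9), the sequences

$$\alpha_i=K^{-i}f(z+id),\qquad\beta_j=K^{-j}f(z'+jd)\qquad(i,j\ge0)$$

are nonincreasing. Summation by parts gives

$$\sum_{i+j=J+1}\alpha_i\beta_j=\sum_{i+j=J}\alpha_i\beta_j+\alpha_{J+1}\beta_{J+1}-\Sigma,\qquad\Sigma=\sum_{i+j=J}(\alpha_i-\alpha_{J+1})(\beta_j-\beta_{j+1})\ge0.\tag{2.11}$$

Integrated against $K^Jdz$, the first two sums give $K^{-1}P^c(X+d)$ and $P^c(X)$.

If $z'<c'$, the term $\alpha_{J+1}\beta_0\ge\alpha_{J+1}\beta_{J+1}$ is absent from $P^{c'}(X+d)$, so no remainder is left. Otherwise $a=z'-d$ lies in $[c'-d,c)$, and the remainder is

$$K^J\alpha_{J+1}\beta_{J+1}=f(X-a)\,K^{-J-2}f(a+(J+2)d).$$

The point $a+(J+2)d=X+d-z$ lies in $[x,x+(J+2)d]$. By (2.8) and (2.9), $K^{-J-2}f(a+(J+2)d)\le\lambda(a)$. ∎

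#### 2.2.3 Estimating $C_{12}$

**Proposition 2.2.** *If $\epsilon_0$ is small enough, then at every contact pair*

$$\frac{Q[f](y)}{\varrho(y)f(y)}-\frac{Q[f](x)}{\varrho(x)f(x)}\le-\frac{\xi\,\mathcal E}{10}.$$

**Proof.** Put $q=Q[f](x)$ and $S=q-Q[f](y)/K$. The proof of Lemma 2.3, with $c=c'=0$ and $X=x$, gives

$$S\ge3\int_x^yf+S_1+S_2,$$

where

$$S_1=\int_0^dK^J\Sigma\,dz,\qquad S_2=2\int_0^\infty f(z)\big[f(x+z)-K^{-1}f(y+z)\big]dz.$$

Both integrands are nonnegative.

Let $\Xi=(\sqrt{y/x}-1)^{-1}\ge2x/d$. The left side in the proposition equals $-\xi q-S/\varrho(y)$, and $1/\varrho(y)\ge\xi\,\Xi$. So it suffices to prove

$$q+\Xi S\ge\mathcal E/10.\tag{2.12}$$

**Case 1: $d\ge x$.** Here $D=0$ on $[0,x]$. By (2.10), and because $f\ge1$ on $[x,y]$,

$$q+\Xi S\ge2x+\frac{3x}d\int_x^yf+2\int_x^\infty f(b)f(x+b)\,db.$$

If $d\le2x$, this gives (2.12). If $d>2x$, the last term is at least $\int_x^d(f(b)+f(x+b))db\ge\int_x^yf$, and (2.12) follows again.

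For $d<x$ we shall prove that

$$\Xi(S_1+S_2)\ge2.1\int_d^x(f-1)_+D.\tag{2.13}$$

Together with (2.10) and $D\le2$, this gives

$$q+\Xi S\ge0.1\int_0^xfD-5.2\,x+\frac{6x}d\int_x^yf\ge\mathcal E/10.$$

**Case 2: $d<x$ and $u(x)\ge0.95$.** Let $k(b)=K^{-\lfloor b/d\rfloor}$ and $p=(u-k)_+$. For each pair with $i+j=J$, formula (2.11) gives $\Sigma\ge(\alpha_i-\alpha_{J+1})(\beta_j-\beta_{J+1})$.

Put $b=z+id$. Since $f\le K$ on $[x,y]$,

$$K^i(\alpha_i-\alpha_{J+1})\ge p(x-b)+(f(b)-1)_+,\qquad K^j(\beta_j-\beta_{J+1})\ge p(b)+(f(x-b)-1)_+.$$

Average over the $J+1\le y/d$ pairs and integrate in $z$. Since $y\le2x$ implies $\Xi\ge1.2\,y/d$, we get

$$\Xi S_1\ge2.4\int_d^x(f-1)_+(u-k).$$

Next let $e(b)=\sup_{z\le b}(1-f(x+z))_+$, so that $0\le e\le1$ and $D\le1-u+e$. For $d\le z\le b$,

$$\int_0^z\big[f(x+s)-K^{-1}f(y+s)\big]ds\ge\int_x^yf-K^{-1}\int_{x+z}^{y+z}f\ge d\,(1-f(x+z)).$$

On $[0,b]$ we have $f\ge e^{-\omega(b)}f(b)\ge u(b)k(b)f(b)$. Hence $S_2\ge2d\,(ukfe)(b)$ for every $b\in[d,x]$. Averaging in $b$,

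$$\Xi S_2\ge4\int_d^xf\,u\,k\,e.$$

It remains to check that $2.4(u-k)+4uke\ge2.1(1-u+e)$ on $[d,x]$. This inequality is affine in $e$, so we check the two endpoints.

- For $e=0$, note that $(i+2)^{1/4}-1\le i/3$ for $i\ge1$. So (2.8) gives $k\le u^3$, and the inequality follows from $2.4u(1+u)\ge2.1$.
- For $e=1$, the left side is at least $2.4u$, and $2.4u\ge2.1(2-u)$ because $u\ge0.95$.

**Case 3: $d<x$ and $u(x)<0.95$.** Let $\lambda=y/d$. Since $\omega(y)-\omega(d)>0.05$, (2.8) gives

$$\lambda\ge e^{0.2/\epsilon_0},\qquad\log K\ge0.05\,\lambda^{-1/4},\qquad u(x)\ge\lambda^{-1/4}.$$

It also gives $\beta_{j+2}\le K^{-1/2}\beta_j$. Adding consecutive terms of $\Sigma$,

$$2\Sigma\ge(1-K^{-1/2})\sum_{i+j=J,\ i\ge1}(\alpha_i-\alpha_{J+1})\beta_j .$$

Since $\Xi\ge\lambda$, it follows that

$$\Xi S_1\ge\frac\lambda2(1-K^{-1/2})\,u(x)\int_d^x(f-1)_+\ge c_0\sqrt\lambda\int_d^x(f-1)_+,$$

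with $c_0$ absolute. This implies (2.13) if $\epsilon_0$ is small. ∎

#### 2.2.4 Estimating $C_{22}$

**Proposition 2.3.** *At a contact pair,*

$$\frac{C_{22}[f](y)}{f(y)}-\frac{C_{22}[f](x)}{f(x)}\le3\xi\mu\,\mathcal E,\qquad\mu=\int_0^y\min(\varrho,1/\xi)\,f\le N.$$

**Proof. Step 1: Estimating $C_{22}^1$.** The kernel of the gain term is nonincreasing in $x$ for fixed $x_3,x_4$, and $f(y)\ge f(x)$. The loss frequency is $\int f(b)j(x,b)db$, where

$$\varrho(x)j(x,b)=|x-b|\,\varrho(\min(x,b))+2\int_0^{\min(x,b)}\varrho.$$

Differentiation shows that $\partial_xj\ge0$. So $C_{22}^1$ makes a nonpositive contribution.

**Step 2: Estimating $C_{22}^2$.** Fix $s$ in (2.7). Let $c=c_s(x)$, $c'=c_s(y)$ and $\bar c=\min(c',x)$. Then $c\le\bar c\le c'\le c+d$. Write $I_a=\int_{c'}^\infty f(b)f(x+b-a)db$.

Lemma 2.3 and the formula for $\nu^c$ give

$$K^{-1}G^{c'}(y)\le G^{\bar c}(x)+\int_{c'-d}^{\bar c}\lambda(a)I_a\,da,\qquad\nu^{c'}(y)\ge\nu^{\bar c}(x)+2\int_{c'-d}^{\bar c}I_a\,da.$$

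When $c'>x$, the second inequality uses $\nu^x(x)=0$. Subtracting,

$$K^{-1}R^{c'}(y)-R^{\bar c}(x)\le-\int_c^{\bar c}(2-\lambda(a))I_a\,da.$$

Now add $R^{\bar c}(x)-R^c(x)=-\int_c^{\bar c}B^a\,da$. With $g=f(x+b-a)$, formula (2.6) yields

$$K^{-1}R^{c'}(y)-R^c(x)\le\int_c^{\bar c}\Big\{-f(a)Q^a[f](x)+\lambda(a)\int_a^\infty f(b)g\,db+2\int_a^{c'}f(b)g\,db\Big\}da.$$

Insert (2.10) and combine the first two terms. Their part $b>x$ is nonpositive. For $b<x$, treating $g\le2$ and $g>2$ separately,

$$2f(a)\big(2-u(b-a)-g\big)+\lambda(a)g\le2f(a)D(b)+2.$$

In the third term $0\le b-a\le d$. Therefore

$$K^{-1}R^{c'}(y)-R^c(x)\le\int_c^{\bar c}\Big\{f(a)\Big(x+2\int_0^xfD\Big)+2\int_a^xf\Big\}da+2\int_c^{c'}f\int_x^yf.$$

The set of $s$ with $c_s(x)<a<c_s(y)$ has measure at most $\min(1,\xi\varrho(a))$, and it is empty for $a>y$. Moreover $\int_0^x\varrho(a)\int_a^xf\,da\le x\mu$. Integration in $s$ finishes the proof. ∎

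#### 2.2.5 Propagation of the modulus

**Proposition 2.4.** *Under (2.5), inequality (2.9) holds on $[0,t_\eta]$, with $A$ independent of small $\eta$.*

**Proof.** Since $|\psi_0(y)-\psi_0(x)|\le C\min(1,|y-x|^{1/4})$, the function $f_0$ satisfies (2.9) with some $A=A_0$. So do the data of (2.4).

Put $A(t)=2A_0e^{\Lambda t}$. As $f$ is positive and Lipschitz, (2.9) is strict for small $d$. If it ever fails, there is thus a first time with a contact pair, and at that time

$$\partial_t\log\frac{f(y)}{f(x)}\ge\partial_t\omega(d)\ge\tfrac12\epsilon_0\Lambda\min(1,d^{1/4}).\tag{2.14}$$

The sink and the linear terms of $C_{12}$ contribute nonpositively to the left side, because $f(y)\ge f(x)$ and $x/\varrho(x)$ is increasing. By Propositions 2.2 and 2.3, the left side is at most $\xi\mathcal E\,(3\mu-n/10)$.

If $y\le r_0$, then $\mu\le m(r_0)$. If $y>r_0$ and $x\le r_1$, with $r_1$ small, then $\mu\le m(r_0)+2N\varrho(r_1)r_0^{-1/2}$. So we can fix $r_1$ such that $\mu\le n_*/30$ whenever $x\le r_1$. For such $x$, (2.14) is impossible.

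For $x\ge r_1$ we have $\xi\le\min(x^{-1/2},dx^{-3/2})$, and

$$\int_x^yf\le C,\qquad\int_0^xfD\le\frac{2N}{\sqrt d},\qquad xf(x)\le\frac2{u(x)}\int_{x/2}^xf\le C(y/d)^{1/4}.$$

Hence $\xi\mathcal E\le C\min(1,\sqrt d)$, with $C$ independent of $A$. This contradicts (2.14) for large $\Lambda$. ∎

### 2.3 Pointwise estimates near zero energy

Write $\theta(x)=xf(x)$. From now on (2.9) holds, and $\omega(x)\le Cx^{1/4}$.

#### 2.3.1 The collision operators at a touching point

The linearization of $Q$ at $1/x$ (cf. [6, 7]) is

$$\mathcal L\psi(x)=\int_0^\infty\frac{4\min(s,1)}{|1-s^2|}\big(\psi(xs)-\psi(x)\big)ds.$$

One computes $\mathcal L\log=\pi^2/2-\pi^2/6=\pi^2/3$. Since $s^{1/4}-1\ge\frac14\log s$, this gives $\mathcal Lx^{1/4}\ge\frac{\pi^2}{12}x^{1/4}$. Put

$$m^*=\int\varrho(\min(b,x))f(b)\,db\le N,\qquad\mathcal T=\int\min(1,b^2/x^2)f(b)\,db.$$

**Lemma 2.4.** *For each $L\ge1$ there is $\kappa_0>0$ with the following property. Let $\tau=\theta(x)>0$, and let $\psi\in C^2(0,\infty)$ satisfy*

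$$\psi(x)=0,\qquad|z\psi'|+|z^2\psi''|\le\kappa\max(z/x,x/z)^{1/4},\qquad\kappa\le\kappa_0\tau.$$

*Put $I=\frac\tau2\int_x^{Lx}|\tau+\psi-\theta|\,xz^{-2}dz$.*

*(i) If $\theta\le\tau+\psi$ everywhere, then at $x$, with $C$ absolute,*

$$xQ[f]\le\tau\mathcal L\psi-I+C\kappa^2+C\tau^2\omega(x),$$

$$Q[f]\le Cf\mathcal T,\qquad\varrho\,\partial_tf\le nQ[f]+C\mathcal T(m^*f+N).$$

*(ii) If $\tau+\psi\le\theta\le M$ everywhere, $x\le1$ and $f(x)\le1/\eta$, then at $x$, with $C$ depending only on the mass and energy,*

$$xQ[f]\ge\tau\mathcal L\psi+I-CM\kappa^2/\tau,\qquad\varrho\,\partial_tf\ge nQ[f]-Cf\,(m^*\mathcal T+\varrho).$$

**Proof. Step 1: Estimating $Q$.** By scaling take $x=\tau=1$, and write $\omega$ for the number $\min(1,\omega(x))$. We have

$$\tfrac12Q[f](1)=\int_0^{1/2}\Big\{f(z)\Delta_zf(1)+f(1-z)\big[f(2-z)-2\big]\Big\}dz+\int_1^\infty f(z)f(1+z)\,dz.$$

This vanishes for $f=1/z$. For $v=(1+\psi)/z$, expansion gives $Q[v](1)=\mathcal L\psi(1)+O(\kappa^2)$.

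Replace $f(1+z)$ and $f(2-z)$ by the corresponding values of $v$. This gives an upper bound in case (i) and a lower bound in case (ii). Up to a term independent of $f$, the braces become $XY$, where

$$X=f(z)+v(2-z)-2,\qquad Y=f(1-z)+v(1+z)-2.$$

Put

$$X_+=\Delta_{1-z}v(1),\quad Y_+=\Delta_zv(1),\quad X_-=1-v(2-z),\quad Y_-=1-v(1+z).$$

When $\psi=0$, these four numbers are

$$\frac{2(1-z)^2}{z(2-z)},\qquad\frac{2z^2}{1-z^2},\qquad\frac{1-z}{2-z},\qquad\frac z{1+z},$$

so that $X_+Y_+=4X_-Y_-$. In general $X_+$ is multiplied by $1+O(\kappa z^{-1/4})$, and the other three by $1+O(\kappa)$. Thus $Y_+>0$, and $X_+Y_+\ge X_-Y_->0$ unless $z\le C\kappa^4$.

In case (i), (2.9) gives $f\ge1-\omega$ on $(0,1)$. Hence $-X_--\omega\le X\le X_+$ and $-Y_--\omega\le Y\le Y_+$, and so

$$XY\le X_+Y_++C\omega+C1_{z\le C\kappa^4}.$$

In case (ii), $X\ge\max(X_+,-2)$ and $Y_+\le Y\le2M$, and so

$$XY\ge X_+Y_+-CM1_{z\le C\kappa^4}.$$

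Finally, $\int_1^\infty f(z)v(1+z)dz$ differs from its value for $f=v$ by $\int_1^\infty(f-v)(z)v(1+z)dz$. On $[1,L]$ we have $v(1+z)\ge1/(4z)$, which produces the term $I$. The factor $v(1+z)$ can be negative only in case (ii) and only for $z\ge c_0\kappa^{-4}$. That region contributes $O(M\kappa^4)$.

**Step 2: The other terms.** In case (i), $f\le Cf(x)$ on $[x/2,\infty)$, and $\Delta_zf(x)\le Cf(x)z^2/x^2$ for $z\le x/2$. Hence $Q^a[f](x)\le Cf(x)\mathcal T$ for $0\le a<x$. Similarly,

$$\varrho(x)G^x(x)\le Cf(x)m^*\mathcal T,\qquad\int_0^x\varrho(a)P^a(x+a)\,da\le Cm^*\mathcal T.$$

The linear gain of $C_{12}$ and the gain of $C_{22}^1$ contribute at most $CN\mathcal T$ to $\varrho\,\partial_tf$. Now use (2.6) and (2.7).

In case (ii), $\Delta_zf(x)\ge0$ for $z\le x/2$, so $Q^a[f](x)\ge-Cf(x)\mathcal T$. The last term of (2.6) contributes at least $-2f(x)m^*\mathcal T$. The remaining loss frequencies are bounded for $x\le1$, and the sink vanishes. ∎

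#### 2.3.2 The upper bound

**Proposition 2.5.** *If $\epsilon_1$ is small enough, then under (2.5) we have $\theta\le M$ on $[0,t_\eta]$, with $M$ independent of small $\eta$.*

**Proof.** Let $\gamma<1/4$ be a small absolute constant. For $r<1$ to be chosen, put

$$s(z)=\gamma\min\big(1,(z/r)^{1/4}\big),\qquad U(z)=\exp\int_z^1s(z')\frac{dz'}{z'}.$$

Then $U=z^{-\gamma}$ for $z\ge r$, and $U\le Cr^{-\gamma}$. Initially $\theta<M_0U$, for some $M_0\ge2$ independent of $r$ and $\eta$.

Suppose that $\theta$ first touches $M_0e^{\Lambda t}U$ at a point $x$. There $\partial_tf\ge\Lambda f$. Also $x\ge\eta$, because $f<2/\eta$.

Since $\log U$ is concave in $\log z$, Lemma 2.4(i) applies with $\psi=\tau((z/x)^{-s}-1)$, $s=s(x)$ and $\kappa=3s\tau$. Here $\mathcal L\psi=\tau(-\pi^2s/3+O(s^2))$. For $x\le1$ we have $\tau\ge1$ and $\mathcal T\le C\tau\log(e+r/x)$. Therefore, with $C$ absolute,

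$$\tau^{-2}x\varrho\,\partial_tf\le-2n_*s(x)+CN\omega(x)+C(m^*+Nx)\log(e+r/x).\tag{2.15}$$

We distinguish three ranges of $x$.

- *The range $r\le x\le r_2$.* We have $m^*\le\epsilon_1n_*+N\varrho(x)r_0^{-1/2}$. Fix $\epsilon_1$, and then $r_2$, so that the right side of (2.15) is negative in this range. Neither choice depends on $r$ or $\Lambda$. We will take $r\le r_2$.
- *The range $x\ge r_2$.* The energy bound gives $\mathcal T\le Cx^{-3/2}\le C\min(1,f(x))$. Lemma 2.4(i) then gives $\partial_tf\le Cf$, with $C$ independent of $r$ and $\Lambda$. Fix $\Lambda>C$.
- *The range $\eta\le x\le r$.* The barrier and the bound $f<2/\eta$ give $m^*\le Cr^{-\gamma}\sqrt x\log(e/x)$. So the right side of (2.15) is at most $x^{1/4}(Cr^{-\gamma}-2n_*\gamma r^{-1/4})$. This is negative for small $r$.

Hence no touching point exists. ∎

#### 2.3.3 The limit at zero energy

**Proposition 2.6.** *Consider a sequence $\eta\to0$ of solutions satisfying (2.5). Suppose that there are $c_*,r_*>0$ such that, on each compact subset of $(0,r_*)$, we have $\theta\ge c_*$ for $t\le t_\eta$ and small $\eta$. Then there is $\beta>0$ such that for every $\varepsilon>0$ there is $B$ with*

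$$\limsup_{\eta\to0}\ \sup_{t\le t_\eta}\big(\theta(t,x)-\theta(t,y)\big)\le\varepsilon+B\max(x,y)^{\beta/2}\qquad(x,y>0).$$

**Proof.** We choose the parameters in the order $L,\beta,B,\delta,\eta$, with $\beta\le1/2$. The constants $C,c_0$ do not depend on them. Put

$$\Phi(x,y)=\big(\sqrt x+\sqrt y-(xy)^{1/4}\big)^\beta,\qquad\ell(z)=\log(1+1/z),$$

$$Z=\theta(x)-\theta(y)-\varepsilon-B\Phi(x,y)-\delta\ell(x)-\delta\ell(y).$$

It suffices to show that $Z<0$.

Since $\theta\le M$, we have $Z<0$ unless $x,y\in[r_\delta,r_B]$. Here $r_\delta>0$, and $r_B\to0$ as $B\to\infty$. Because $xf_0$ has a limit at zero, $Z<0$ at $t=0$ for large $B$ and small $\eta$.

At a first zero of $Z$ we have $\partial_t\theta(x)\ge\partial_t\theta(y)$ and $\theta(x)\ge\theta(y)\ge c_*$. Apply Lemma 2.4, with $2L$ in place of $L$: part (i) at $x$ and part (ii) at $y$, with

$$\psi_1(z)=B[\Phi(z,y)-\Phi(x,y)]+\delta[\ell(z)-\ell(x)],$$

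$$\psi_2(z)=-B[\Phi(x,z)-\Phi(x,y)]-\delta[\ell(z)-\ell(y)].$$

Put $W=B\Phi(x,y)\le M$, $\mu_1=\min(1,x/y)^{1/4}$ and $\mu_2=\min(1,y/x)^{1/4}$. We use four facts.

1. Differentiation shows that the hypothesis of the lemma holds with $\kappa_i=C(\beta W\mu_i+\delta)$.
2. $\mathcal L\ell(z)=-\pi^2/3+O(\sqrt z)$. So, for small $\delta$, the terms in $\delta$ and $\delta^2$ together have a favourable sign.
3. At $x$ we have $m^*\le C\sqrt x\log(1/x)$ and $\mathcal T\le C\log(1/x)$. The errors other than $C\kappa_1^2$ are therefore at most $Cx^{1/4}\le CW\mu_1/B$. The same holds at $y$.
4. $\Phi(z,y)=y^{\beta/2}\big[1-\beta(z/y)^{1/4}+\beta e(z/y)\big]$, with $|se'(s)|\le C\sqrt s$ for all $s>0$. Hence $\mathcal L[\Phi(\cdot,y)](x)\le-c_0\beta\Phi\mu_1$ when $x\le y/L$ and $L$ is large.

Set $E_1=\varrho(x)\partial_t\theta(x)/n$ and $E_2=-\varrho(y)\partial_t\theta(y)/n$. For small $\beta$ and large $B$, these facts give

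$$E_i\le C\beta W-I_i\quad\text{always},\qquad E_i\le-c_0\beta W\mu_i\quad\text{if }\mu_i\le L^{-1/4}.$$

For small $\eta$, $\varrho$ is comparable to the square root on $[r_\delta,r_B]$. We now show that $E_1/\varrho(x)+E_2/\varrho(y)<0$, which is a contradiction.

If $y\le x/L$, this sum is at most $\beta Wx^{-1/2}(C-c_0L^{1/4})$. It is negative for large $L$. The case $x\le y/L$ is symmetric.

In the remaining case, for $\max(x,y)\le z\le2\max(x,y)$,

$$\big(\theta(x)+\psi_1(z)-\theta(z)\big)+\big(\theta(z)-\theta(y)-\psi_2(z)\big)\ge W+\varepsilon-C_L(\beta W+\delta)\ge W/2.$$

So $I_1+I_2\ge c_LW$, and the sum is negative for small $\beta$. ∎

### 2.4 Weak–strong uniqueness

**Proposition 2.7.** *Let $F$ be regular on $[0,T]$, and let $\tilde F$ be a measure solution with the same datum. Then $\tilde F=F$ on $[0,T]$.*

**Proof.** By weak continuity in time, it suffices to prove this on a short interval $[0,t_1]$. Put

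$$H=\tilde F-F,\qquad h=\tilde f-f,\qquad w(x)=x^{1/8}+x,\qquad Y=\int w\sqrt x\,d|h|.$$

By conservation of mass, the total variation of $H$ satisfies $\|H\|\le2\int\sqrt x\,d|h|$.

Let $v(x)=\Theta(0)/x$, and let $L\ge2$ and $\varepsilon>0$ be given. By (R3) and Theorem 1.2, for small $t_1$ and all small $r$ we have, on $[0,t_1]$,

$$|f-v|\le\varepsilon/x\ \text{ on }(0,2Lr),\qquad\tilde f\ge\tfrac23v\ \text{ on }(0,r].\tag{2.16}$$

**Step 1: The equation for $|h|$.** With $z=b-a$, define

$$J_{a,b}f(x)=1_{x>a}f(x+z)+1_{x>b+z}f(x-z)-2\cdot1_{x>b}f(x).$$

Subtracting the two weak formulations gives $\partial_t(\sqrt xh)=\tilde{\mathcal A}^*h+S_0+S_1+S_2+S_3$. Here $S_2$ and $S_3$ are the differences of the $\mathcal S$ and $\mathcal J$ terms, and

$$S_0=2\tilde n\int J_{0,b}f\;h(db),$$

$$S_1=2\iint_{0<a<b}J_{a,b}f\;\tilde F(da)h(db)+2\iint_{0\le a<b}J_{a,b}f\;H(da)f(db).$$

The term $S_0$ is not small. We combine it with a part of the gain in $\tilde{\mathcal A}^*h$. Let

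$$k_b(x)=1_{b<x<2b}\big(2v(x)-v(x+b)\big),\qquad\mathcal Bh=2\tilde n\int_0^rk_b\,h(db).$$

Direct calculation gives $0\le k_b(x)\le\frac23v(x-b)$ on $(b,2b)$. By (2.16), the gain kernel of $\tilde{\mathcal A}^*-\mathcal B$ is still nonnegative.

Apply Lemma 2.2, use $|h|=2h_+-h$, and let $\zeta\to0$. The part of $\mathcal B$ with jumps below $\zeta$ is locally $O(\zeta)$. We obtain

$$\partial_t(\sqrt x|h|)\le\tilde{\mathcal A}^*|h|+\big(|S_0+\mathcal Bh|-\mathcal B|h|\big)+|S_1|+|S_2|+S_3^\sharp.$$

To define $S_3^\sharp$, write $S_3$ weakly as $\iint\mathcal J[\varphi]\,H(dy)(F+\tilde F)(dz)$. Then replace $H$ by $|H|$ and $-\varphi(z)$ by $+\varphi(z)$.

We test with $w$, and call the five resulting terms $\mathcal N,\mathcal M_0,\dots,\mathcal M_3$. To justify this, cut $w$ off near $0$ and $\infty$, keeping the bound $|\Delta_zw(c)|\le Cz^2c^{-2}w(c)$. By (2.3), Lemma 2.1 and the estimates below, all terms are integrable in time, so dominated convergence applies.

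Since $w$ is concave, we may keep only $a=0$ and $b\in[x/2,x]$ in $\tilde{\mathcal A}w(x)$. This gives

$$\mathcal N\le-c_0\int x^{1/8}\tilde f([x/2,x])\,d|h|.$$

**Step 2: Estimating $\mathcal M_1$, $\mathcal M_2$ and $\mathcal M_3$.** From $|g|=2g_+-g$, (R1) and (R2), we get for $z\le\rho\le2$

$$\int_\rho^\infty w\,|f(x+z)-f(x)|\,dx\le C\big(z^{1/4}+z\rho^{-7/8}\big).\tag{2.17}$$

It follows that $\int w|J_{a,b}f|\le C\min(b^{1/8},1)$. Indeed, for $b\le1$, use (2.17) on $x>2b$ and (R1) on $x\le2b$. For $b>1$, use $\int wf\le C$. Hence

$$\mathcal M_1\le C\int\tilde m(x)w\,d|h|+C\|H\|.$$

In $\mathcal S$ we have $c\le2b$, and the weight is at most $\sqrt a$. Write the difference of the products as $h\otimes f\otimes f+\tilde f\otimes h\otimes f+\tilde f\otimes\tilde f\otimes h$. Then

$$\mathcal M_2\le C\|H\|+C\int\tilde m(x)\big(1+\tilde f([x/2,x])\big)w\,d|h|.$$

Finally, $w(x)+w(x_*)+w(z)-w(y)\le C(1+y^{1/8}+z)$ when $x+x_*=y+z$. By Lemma 2.1,

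$$\mathcal M_3\le C\int(1+x)\,d|H|.$$

**Step 3: Estimating $\mathcal M_0$.** The function $J_{0,b}v+k_b$ equals $v(x+b)$ on $(0,b)$, zero on $(b,2b)$, and $\Delta_bv$ beyond $2b$. It is therefore nonnegative, and

$$\int w\,|J_{0,b}v+k_b|-\int wk_b=\int w\,J_{0,b}v=\int_b^\infty v\,\Delta_bw\le0.$$

For $b\le r$, use (2.16) on $x\le Lb$. On $x>Lb$, use (2.17) and the explicit form of $v$. This gives

$$\int w\,|J_{0,b}(f-v)|\le C\big(\varepsilon L^{1/8}+L^{-7/8}+r^{1/8}\big)b^{1/8}.$$

The range $b>r$ contributes at most $C_rY$ to $\mathcal M_0$.

**Step 4: Conclusion.** By (2.16), $\tilde f([x/2,x])\ge c_0$ for $x\le r$. Collecting the estimates,

$$Y'\le\Big[-c_0+C\big(\varepsilon L^{1/8}+L^{-7/8}+r^{1/8}+\tilde m(r)\big)\Big]\int_0^rx^{1/8}\tilde f([x/2,x])\,d|h|+C_rY.$$

The constants $c_0,C$ do not depend on $L,\varepsilon,r$. Choose $L$ large, then $\varepsilon$ small, then $r$ small. By Proposition 2.1 the bracket is then negative. Gronwall's lemma gives $Y=0$, and hence $H=0$. ∎

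### 2.5 Proof of Theorem 1.1

Let $\tilde F$ be any global measure solution with datum $F_0$. One exists by [15]. Fix $T$. By Proposition 2.1, $n_*=\frac12\min_{[0,T]}\tilde n$ is positive, and there is $r_0$ with $\tilde m(r_0)\le\epsilon_1n_*/2$ on $[0,T]$.

Let $f^\eta$ solve (2.4), and let $t_\eta\le T$ be the largest time up to which (2.5) holds. Extend $f^\eta$ as a constant in time after $t_\eta$. Along a subsequence, $t_\eta\to t_*$.

**Step 1: Passing to the limit.** By Propositions 2.4 and 2.5, (R1) and (R2) hold uniformly in $\eta$, and hence so does (2.17). The second moments are bounded, and $\varrho f^\eta\le Cx^{-1/2}$. Thus the functions $\varrho f^\eta(t)$ lie in a compact subset of $L^1((1+x)dx)$.

The sink acts only on $x\le M\eta$ and removes a bounded mass. It therefore vanishes in the limit against test functions with $\varphi(0)=0$. The weak formulation also gives equicontinuity in time. So, along a subsequence,

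$$\varrho f^\eta\to\sqrt xf\quad\text{in }C\big([0,T],L^1((1+x)dx)\big).$$

Written with respect to $dF$, the cubic kernels in (2.1) are bounded, and the quadratic kernel grows at most like a square root. They converge pointwise as $\eta\to0$. With $n=N-\int\sqrt xf$, the limit $F$ therefore satisfies (1.2) on $[0,t_*]$. It conserves energy because its second moment is bounded.

**Step 2: The limit is regular.** Theorem 1.2 gives $xf\ge c_0$ near zero. By (2.9),

$$xf^\eta(x)\ge e^{-\omega(x)}\int_x^{2x}f^\eta,$$

so the hypothesis of Proposition 2.6 holds. Hence $xf(t,x)$ converges, uniformly in $t$, to a positive limit $\Theta(t)$. The function $\Theta\log2$ is the uniform limit of $\int_x^{2x}f$, so $\Theta$ is continuous.

**Step 3: Global regularity and uniqueness.** Proposition 2.7 gives $F=\tilde F$ on $[0,t_*]$. By Step 1, both inequalities in (2.5) are then strict at time $t_\eta$ for small $\eta$. This forces $t_\eta=T$.

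Thus every measure solution is regular on every interval $[0,T]$. By Proposition 2.7, there is only one. By (R1) and (2.17), $C_{12}[f]$ and $C_{22}[f]$ are locally integrable, so (1.1) holds almost everywhere.

**Step 4: The condensate equation.** Take $\varphi=e^{-x/r}$ in (2.1), integrate in time, and let $r\to0$. Rescale the energies by $r$. By (R1), (R3) and dominated convergence, the part $a=0$ of the first term tends to

$$2n\Theta^2\iint_{0<b<c}\frac{e^{-c}(e^b+e^{-b}-2)}{bc}\,db\,dc=-2n\Theta^2\int_0^1\frac{\log(1-s^2)}s\,ds=\frac{\pi^2}6n\Theta^2.$$

The same rescaling shows that the part $a>0$ and $\mathcal S[\varphi]$ are $O(\sqrt r)$.

Finally, $\mathcal J[\varphi](y,z)\to0$ for $y,z>0$, while $\mathcal J[\varphi](0,z)\to-\sqrt z/2$. So the last term of (2.1) tends to $-n\int xf$. This proves (1.3), whose right side is continuous in $t$. ∎

## 3 Proof of Theorem 1.2

By Proposition 2.1, $n\ge n_*>0$. We compare $f$ with the bounded, convex, nonincreasing functions

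$$u(t,x)=\alpha e^{-\Lambda t}\frac{(1-x/R)_+^3}{x+\eta},\qquad0\le\alpha\le\alpha_0.$$

The constants $C$ below do not depend on $\alpha$, $\Lambda$ or small $\eta$. We write $X=x+\eta$. The proof has four parts.

**Part 1: The barrier.** We claim that

$$Q^a[u](x)\ge-C\sqrt x\,u(x)\qquad(0\le a<x).\tag{3.1}$$

For $x\ge R/2$, convexity gives $Q^a[u]\ge-4u(x)\int_{x/2}^xu$, which suffices.

For $x<R/2$, we may take $\alpha e^{-\Lambda t}=1$ by homogeneity. Let $u_1=1/(x+\eta)$, $x'=x-a$ and $\eta'=a+\eta$. Direct integration gives

$$Q^a[u_1](x)=\frac{4\eta'^2\log(1+x'/\eta')}{Xx'(x'+2\eta')}\ge\frac{2\eta^2}{X^3}.$$

The difference $e=u_1-u$ satisfies $0\le e\le C\min(1,1/x)$ and $|e'|\le C/X$. Inserting these bounds in the definition of $Q$, we find

$$Q^a[u](x)\ge2\eta^2X^{-3}-C\log(3/X).$$

This is nonnegative for $x\le\eta$, and at least $-C\sqrt xu$ for $\eta\le x\le R/2$. So (3.1) holds.

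**Part 2: Measures above the barrier.** Fix $\zeta>0$. We write $O(\zeta)$ for measures whose mass on each compact subset of $(0,\infty)$ is $O(\zeta)$, for fixed $\eta$.

Let $\Gamma$ and $\nu_1$ be the gain measure and the loss coefficient of the part $b>\zeta$ of $\mathcal A$. Let $\nu_2$ be the loss coefficient of $\mathcal S$. Explicitly,

$$\int\varphi\,d\Gamma=2\iiint_{a<b<c,\ b>\zeta}\big[\varphi(c+b-a)+\varphi(c-b+a)\big]F(da)f(db)f(dc),$$

$$\nu_1(x)=4\iint_{a<b<x,\ b>\zeta}F(da)f(db),\qquad\nu_2(x)=2\iint_{c>\max(x,b)}\sqrt{(x+b-c)_+}\,f(db)f(dc).$$

Put $v=(u-f)_+$, $p=(f-u)_+$ and $\hat f=u+p=f+v$. A hat denotes quantities built on $\hat F=n\delta_0+\sqrt x\hat f$. We claim that

$$\hat\Gamma-u(\hat\nu_1+\hat\nu_2)\ge-C\sqrt xu-O(\zeta).\tag{3.2}$$

We keep only gain terms that contain a factor $u$. These are absolutely continuous, so we may compute their densities at a point $x$. Only $a\le x$ contributes, and there we split

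$$\hat F(da)=F'(da)+u(x)\sqrt a\,da,\qquad F'\ge n\delta_0.$$

For $F'$, drop the product $p(db)p(dc)$. The terms linear in $p$, with argument $b<x$, include $u(x+b-a)+u(x-b+a)-2u(x)$. For $b>(x+a)/2$, the middle term here comes from the upward jump of $p$ itself. Up to $O(\zeta)$, the contribution of $F'$ is thus at least

$$\int_{[0,x)}\Big(Q^a[u](x)+2\int_a^x\Delta_{b-a}u(x)\,p(db)\Big)F'(da)\ge-C\sqrt xu+2n\,u(x)\int_0^x\frac{b^2}{X^2}\,p(db).$$

We used (3.1) and $u''\ge2u/X^2$.

For $u(x)\sqrt a\,da$, the downward jumps, with $a=x+b-c$, cancel $u\hat\nu_2$ exactly on $b>\zeta$. The rest of $u\hat\nu_2$ is $O(\zeta)$. What remains is the corresponding part of $u\hat\nu_1$, which is at most

$$\tfrac83u(x)^2\int_0^xb^{3/2}\,(u+p)(db).$$

Its $u$ part is at most $C\sqrt xu(x)$. For its $p$ part, use

$$\tfrac83u(x)b^{3/2}\le2nb^2/X^2+Cb,\qquad\int_0^xb\,p(db)\le N\sqrt x.$$

This proves (3.2).

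**Part 3: A small deficit vanishes.** Let $\kappa=\min\big(1,n_*/(4N+4)\big)$. We show that $v\le\kappa$ on $[0,T]$ implies $v=0$.

Apply Lemma 2.2 to $h=u-f$. Then $\sigma p=0$ and $\sigma v=v$, so $\sigma f=\sigma u-v$. The loss coefficient of $\mathcal J$ is at most $C\sqrt x$ for $x\le1$. Among the gain terms we keep $\Gamma$ and the term $2nf((x,\infty))$ coming from $\mathcal J$. This gives

$$\partial_t(\sqrt xv)\le\mathcal Dv-\nu_1v+(\hat\Gamma-\Gamma)-2n1_{v>0}f((x,\infty))+\sigma\big[(C-\Lambda)\sqrt xu+u(\hat\nu_1+\hat\nu_2)-\hat\Gamma\big]+O(\zeta).$$

Fix $\Lambda$ so large that, by (3.2), the bracket is at most $O(\zeta)$.

Expand $\hat\Gamma-\Gamma$ according to

$$F\otimes f\otimes v+F\otimes v\otimes\hat f+\sqrt av\otimes\hat f\otimes\hat f.$$

The first piece combines with $\mathcal Dv-\nu_1v$ to give $\mathcal A^*v$. The other two have total mass at most $8(N+1)\int v(x)\hat f((x,\infty))dx$.

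Let $\zeta\to0$ and test with the concave function $x/(x+r)$, on which $\mathcal A$ is nonpositive. This is allowed because its cut-offs are uniformly Lipschitz and $\iint_{a<b<c}(b-a)F(da)f(db)\le N^2\sqrt c$. Then let $r\to0$. Since $v=0$ initially,

$$\int\sqrt xv(t)\le\int_0^t\!\!\int\Big[8(N+1)\,v(x)\hat f((x,\infty))-2n_*1_{v>0}f((x,\infty))\Big]dx\,ds.$$

By the choice of $\kappa$, the negative term absorbs the part $f$ of $\hat f=f+v$. For the remaining part, since $v$ is supported in $[0,1]$,

$$\int v(x)\int_x^\infty v\le\kappa\int xv\le\int\sqrt xv.$$

Gronwall's lemma gives $v=0$.

**Part 4: Raising the barrier.** For $\alpha=0$ we have $f\ge u$. Increasing $\alpha$ by at most $\kappa\eta$ raises $u$ by at most $\kappa$. By Part 3, the inequality $f\ge u$ persists. After finitely many steps it holds for $\alpha=\alpha_0$. Since $\Lambda$ does not depend on $\eta$, we conclude by letting $\eta\to0$. ∎
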